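\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}
\title[Weak limits and relaxed energy]{Weak limits of smooth maps and the relaxed $p$-energy between arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an integer with $2\leq p<\dim M$. We prove that a map in $W^{1,p}(M,N)$ is a weak sequential limit of smooth maps if and only if its $(p-1)$-homotopy class extends to $M$ and its singularities bound a rectifiable chain of finite mass with coefficients in $\pi_p(N)$. We also compute the relaxed energy exactly, in every homotopy class. No assumption is made on the topology of the closed manifolds $M$ and $N$.
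\end{abstract}
\maketitle

\section{Introduction\label{sec1}}

Let $M^n\subset\R^l$ and $N\subset\R^{\overline l}$ be smooth, compact, connected Riemannian submanifolds without boundary. Fix an integer $p$ with $2\leq p\leq n-1$, and put $k=n-p$ and $E(u)=\int_M|du|^p\,d\HH^n$. We study the space
\[
H_W^{1,p}(M,N)=\{u\in W^{1,p}(M,N):u_i\rightharpoonup u\text{ for some }u_i\in C^\infty(M,N)\}
\]
and, for a homotopy class $\alpha\in[M,N]$, the relaxed energy
\[
\overline E_\alpha(u)=\inf\Big\{\liminf_{i\to\infty}E(u_i):u_i\in C^\infty(M,N),\ [u_i]=\alpha,\ u_i\rightharpoonup u\Big\}.
\]
We write $\overline E(u)$ when no class is prescribed, and $\inf\emptyset=\infty$.

Hang and Lin \cite{HL2} proved that the $(p-1)$-homotopy class of a map in $H_W^{1,p}(M,N)$ extends to $M$. They conjectured that this is the only obstruction to weak density, as is the case when $N$ is $(p-1)$-connected \cite{H}. For $p=2$, Hang \cite{Ha} derived the conjecture and a description of $H_W^{1,2}(M,N)$ from a local theorem of Pakzad and Rivi\`ere \cite{PR}. Later Bethuel \cite{B} found an analytic obstruction in $W^{1,3}(M,S^2)$, and Detaille and Van Schaftingen \cite{DV1} found, for every $p\geq2$, a target for which weak density fails on all $M$. Their examples include $p=2$, so the statements in \cite{Ha} need a restriction on $N$; we do not use them. Thus the description of $H_W^{1,p}(M,N)$ for general $N$ has been open for every $p\geq 2$.

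The model for an answer is the space $W^{1,2}(B^3,S^2)$, where relaxation adds $8\pi$ times the length of a minimal connection between the singularities \cite{BCL,BBC,GMS}. This was extended to higher dimensions for $p=2$ under homological assumptions on $N$ \cite{GM}. Hardt and Rivi\`ere \cite{HR1,HR2} described the bubbling of rational homotopy classes when $n=p+1$. In section I.3 of \cite{HR3} they conjectured that, in some sense, the bubbles always form a chain whose boundary is the singular set of the limit. The case $n=p$, in which there are no singularities, is treated in \cite{DV2}. The closest earlier work is that of Canevari and Orlandi \cite{CO}, for domains in $\R^{p+1}$ and targets such that $\pi_1(N)$ acts trivially on $\pi_p(N)$. They characterize weak limits by a lower semicontinuous envelope of the flat norm of the singular set, and estimate $\overline E$ up to constants. They leave open whether the flat norm itself is finite, as well as the cases of higher dimension and of general targets. We settle these questions for closed $M$, with an exact formula.

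The statements need a few definitions. Regard $G=\pi_p(N)$ as the set of free homotopy classes of maps from $S^p$ to the universal cover $\widetilde N$, with the norm
\[
|g|=\inf\Big\{\int_{S^p}|df|^p\,d\HH^p:f\in C^\infty(S^p,\widetilde N),\ [f]=g\Big\}.
\]
On each small ball, a map $u\in W^{1,p}(M,N)$ has a $W^{1,p}$ lift to $\widetilde N$, unique up to deck transformations \cite{BC}. Pairs consisting of a local lift and an element of $G$, modulo $\pi_1(N)$, form a local system $G_u$ of normed groups on $M$. It is constant if $\pi_1(N)$ acts trivially on $G$.

A \emph{chain} $T=(\Sigma,\theta)$ consists of a countably $k$-rectifiable Borel set $\Sigma\subset M$ and a measurable multiplicity $\theta(x)\in(G_u)_x$. The multiplicity refers to an orientation of the normal space of $\Sigma$ in $M$, and changes sign with it. We put $\|T\|=|\theta|\HH^k\res\Sigma$, and \emph{we always require the mass $\MM(T)=\|T\|(M)$ to be finite}.

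Let $V\subset\R^l$ be a thin tubular neighborhood of $M$. We pull back maps and chains to $V$ by the nearest point projection $\pi_M$. A \emph{simplex} is an oriented affine simplex in $V$. The words ``a.e.'' and ``generic'' refer to Lebesgue measure on its vertices, and likewise for simplexwise affine maps from a finite complex to $V$. A generic $p$-simplex $\sigma$ has an intersection number $T\cdot\sigma$, the sum of the multiplicities at the points where it crosses $T$. For a generic $(p+1)$-simplex $\tau$, the restriction of $u$ to $\partial\tau$ has a homotopy class $o_u(\tau)$. Both lie in $G_u$. We call $T$ a \emph{connection} for $u$ if
\begin{equation}\label{conn}
o_u(\tau)+T\cdot\partial\tau=0\quad\text{for a.e. $(p+1)$-simplex }\tau .
\end{equation}
On a generic finite $p$-complex in $V$, let $u\#T$ be the map obtained from $u$ by adding the sphere $T\cdot\sigma$ on each $p$-simplex $\sigma$. We call $T$ an \emph{$\alpha$-connection} if $u\#T$ is homotopic to the restriction of $\alpha$ on a.e. such complex. Taking the complex $\partial\tau$ shows that this implies \eqref{conn}.

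\begin{theorem}\label{thm1.1}
Let $h:K\to M$ be a Lipschitz triangulation, and let $\mathcal E$ be the set of $u\in W^{1,p}(M,N)$ for which $u_{\#,p}(h)$ extends continuously to $M$. Then
\begin{align*}
H_W^{1,p}(M,N)&=\{u\in\mathcal E:u\text{ has a connection}\}\\
&=\{u\in\mathcal E:u\text{ is locally a weak limit of smooth maps}\}.
\end{align*}
If $u$ belongs to this set and $\alpha\in[M,N]$ extends $u_{\#,p}(h)$, then there are smooth maps $u_i$ with $[u_i]=\alpha$, $u_i\rightharpoonup u$ and $du_i\to du$ a.e.
\end{theorem}

The symbol $u_{\#,p}(h)$ denotes White's homotopy class of $u$ on a generic $(p-1)$-skeleton (\cite{W1}, and section 4 of \cite{HL2}). The local condition means that each point has a neighborhood $U$ such that $u$ is the weak $W^{1,p}(U)$ limit of a sequence in $C^\infty(U,N)$.

\begin{theorem}\label{thm1.2}
For every $u\in W^{1,p}(M,N)$ and $\alpha\in[M,N]$,
\[
\overline E_\alpha(u)=E(u)+\inf\{\MM(T):T\text{ is an $\alpha$-connection for }u\},
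\]
and $\overline E(u)=\inf_\alpha\overline E_\alpha(u)$. Moreover, for every $\alpha$-connection $T$ there are smooth maps $u_i$ with $[u_i]=\alpha$, $u_i\rightharpoonup u$, $du_i\to du$ a.e. and
\[
|du_i|^p\HH^n\rightharpoonup|du|^p\HH^n+\|T\|.
\]
\end{theorem}

For example, the class of Hopf invariant $d$ in $\pi_3(S^2)$ has norm comparable to $|d|^{3/4}$ \cite{R}. So a map in $W^{1,3}(S^n,S^2)$, $n\geq4$, is a weak limit of smooth maps exactly when its Hopf singularities bound a rectifiable set with an integer multiplicity $d$ such that $\int|d|^{3/4}\,d\HH^{n-3}<\infty$.

The second equality in Theorem \ref{thm1.1} gives a corrected form of the conjecture of Hang and Lin. Recall that the $(p-1)$-extension property asks that, for every continuous $f:|K^p|\to N$, the restriction of $f$ to $|K^{p-1}|$ extend to $|K|$.

\begin{corollary}\label{cor1.1}
We have $H_W^{1,p}(M,N)=W^{1,p}(M,N)$ if and only if $M$ has the $(p-1)$-extension property with respect to $N$ and $C^\infty(\overline B{}^n,N)$ is weakly sequentially dense in $W^{1,p}(B^n,N)$.
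\end{corollary}

The next statement gives a precise form of the conjecture in \cite{HR3} for first order spaces. It also identifies the defect measures of minimizing sequences, which were studied by Lin \cite{L}. Its hypothesis holds whenever $\pi_1(N)$ is finite \cite{DK,VS1}. Proposition \ref{prop} is a version for all $N$.

\begin{corollary}\label{cor1.2}
Assume that bounded subsets of $G$ are finite. If $u_i$ are smooth, $[u_i]=\alpha$, $u_i\rightharpoonup u$ and $|du_i|^p\HH^n\rightharpoonup|du|^p\HH^n+\nu$, then $u$ has an $\alpha$-connection $T$ with $\|T\|\leq\nu$. If $(u_i)$ is minimizing for $E$ in $\alpha$, then $\nu=\|T\|$. The infimum of the masses in Theorem \ref{thm1.2} is attained whenever it is finite.
\end{corollary}

We do not determine for which targets every Sobolev map has a connection.

The main difficulty is that the singular set of $u$ is not known in advance to be a flat chain, so the usual compactness theorems do not apply. We work instead with the homotopy class lost on each generic $p$-simplex. A small $(p+1)$-simplex of size $r$ sees a singularity with probability $o(r^p)$, and this suffices both for compactness and for rectifiability. The use of the structure theorem on the concentration set goes back to \cite{HR1}, and the passage from discrete slices to rectifiability goes back to \cite{W2}. The upper bound uses the dipoles of \cite{BCL,BBC}, homogeneous extensions as in \cite{HL2,HL3}, and a truncation in the spirit of \cite{VS2}.

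Section \ref{sec2} collects the tools. In Section \ref{sec3} we attach a chain to a weakly convergent sequence. The theorems and corollaries are proved in Section \ref{sec4}.

\section{Some preliminary lemmas\label{sec2}}

We remove singularities by means of the following result. Dual cells and dual skeletons are always taken in the barycentric subdivision.

\begin{theorem}[{\cite[theorem 6.2]{HL2}}]\label{thmHL}
Let $w\in W^{1,p}(M,N)$ be continuous outside the dual $(k-1)$-skeleton of a Lipschitz triangulation. If $w$ is homotopic to $\alpha\in[M,N]$ on the $p$-skeleton, then $w$ is a strong $W^{1,p}$ limit of smooth maps in the class $\alpha$.
\end{theorem}

\noindent\textbf{Coefficients.}
In dimension $p$ the energy is conformally invariant and points have zero $p$-capacity. Hence every $g\in G$ is represented by a \emph{bubble}: a smooth map $b:\R^p\to\widetilde N$, equal to any prescribed point outside the unit ball, with energy as close to $|g|$ as we wish. Placing two bubbles side by side gives the triangle inequality. Maps of $S^p$ with small energy are null homotopic, so there is $\eps_0>0$ with $|g|\geq\eps_0$ for $g\neq0$.

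Bounded subsets of $G$ may be infinite. For this reason we also use the group $\Gamma$ of bounded sequences $(g_i)$ in $G$, modulo those which are eventually zero, with the norm $\limsup|g_i|$. It contains $G$, carries an isometric action of $\pi_1(N)$, and its nonzero elements have norm at least $\eps_0$. A \emph{$\Gamma$-chain} is defined like a chain, with a multiplicity taking countably many values in $\Gamma$ for each local lift.

A \emph{disc} is a co-oriented set $D=\overline B{}^k_\rho\times\{0\}$ in a $C^1$ chart $B^n_{2\rho}\to M$. By the density and Vitali theorems, for each $\eps>0$ a chain or $\Gamma$-chain can be written as
\begin{equation}\label{discs}
T=P+R,\qquad P=\sum_a g_aD_a,\qquad\MM(R)<\eps ,
\end{equation}
with finitely many disjoint discs whose charts are $(1+\eps)$-bi-Lipschitz. The discs may be chosen to miss a given closed $\HH^k$-null set.

\medskip
\noindent\textbf{Generic simplices.}
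We use generic restrictions as in sections 3 and 4 of \cite{HL2}. On a.e. simplex, $u$ and its lifts restrict to $W^{1,p}$ maps on all faces, with matching traces, and these depend measurably on the vertices. They are continuous on faces of dimension less than $p$. On a $p$-face they are strong limits of continuous maps with the same boundary values, and so they have a homotopy class relative to the boundary. Thus, on the $p$-skeleton of a generic complex $L$, we may use obstruction theory as if $u$ were continuous.

We recall what is needed from chapter VI of \cite{Wh}. For $f:|L^p|\to N$ and a $p$-cochain $c$ with coefficients in $f^*\pi_p(N)$, let $f\#c$ be obtained by adding the sphere $c(\sigma)$ on each $\sigma$. Its obstruction cocycle is $o_f+\delta c$, and $f\#c\simeq f$ if $c$ is a coboundary. A homotopy from $f$ to $f'$ identifies the coefficient systems and gives $f\#c\simeq f'\#c$. A homotopy on $|L^{p-1}|$ alone gives $f'\simeq f\#c$, where $c$ is the difference cochain.

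Let $Z$ be an integer Lipschitz $k$-cycle in a coordinate ball, and $g$ a coefficient on that ball. Since $Z$ bounds in the ball, $gZ$ induces a coboundary on a generic complex. We call finite sums of such chains \emph{trivial}. Adding a trivial chain preserves connections and $\alpha$-connections.

Parametrize each simplex $\sigma$ affinely by the standard simplex. Let $E(w,\sigma)$ be the $p$-energy of $w\circ\pi_M\circ\sigma$, and let $E(w,\partial\sigma)$ be the sum of these energies over the facets. In integrals and measures with respect to $\xi\in\R^l$, only translations keeping the simplices in the set under consideration are counted. For a $p$-simplex $\sigma$, Fubini's theorem and the area formula give
\begin{equation}\label{avg}
\begin{split}
\int E(w,\sigma+\xi)\,d\xi&\leq C(\operatorname{diam}\sigma)^pE(w),\\
\int|T\cdot(\sigma+\xi)|\,d\xi&\leq C\HH^p(\sigma)\MM(T).
\end{split}
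\end{equation}
There are local versions. If $\pi_M\circ(\sigma+\xi)$ is $\lambda$-Lipschitz with values in $A\subset M$ for all $|\xi|\leq\rho$, then
\begin{equation}\label{loc}
\begin{split}
\rho^{-l}\int_{B_\rho}E(w,\sigma+\xi)\,d\xi&\leq C\lambda^p\rho^{-n}\int_A|dw|^p\,d\HH^n,\\
\rho^{-l}\int_{B_\rho}|T\cdot(\sigma+\xi)|\,d\xi&\leq C\lambda^p\rho^{-n}\|T\|(A).
\end{split}
\end{equation}
The estimates for $w$ hold for simplices of any dimension. By \eqref{avg}, condition \eqref{conn} is preserved under convergence in mass.

\begin{lemma}\label{lem2.1}
Let $u\in W^{1,p}(M,N)$ and let $T$ be a $\Gamma$-chain. There is a function $\omega$, with $\omega(r)\to0$ as $r\to0$, such that for a.e. $(p+1)$-simplex $\tau$ of diameter at most $r$,
\[
|\{\xi:o_u(\tau+\xi)\neq0\}|+|\{\xi:T\cdot\partial(\tau+\xi)\neq0\}|\leq\omega(r)r^p .
\]
\end{lemma}

\begin{proof}
If $o_u(\tau)\neq0$, then $E(u,\partial\tau)\geq\eps_0/C$. For a small constant $\kappa$, the points where $|du|\leq\kappa/r$ contribute less than half of this bound. So the first measure is at most $Cr^p\int_{\{|du|>\kappa/r\}}|du|^p$.

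For the second measure use \eqref{discs}. We have $P\cdot\partial\tau=0$ unless $\pi_M(\tau)$ meets some $\partial D_a$, which has codimension $p+1$. By \eqref{avg} for $R$, the measure is at most $C(P)r^{p+1}+C\eps r^p$, and $\eps$ is arbitrary.
\end{proof}

\noindent\textbf{Random triangulations.}
Fix a simplexwise affine map $h_0:K\to V$ such that $\pi_M\circ h_0$ is a smooth triangulation. Let $K_m$ be the $m$-th edgewise subdivision of $K$ \cite{EG}. It cuts each $j$-simplex into $m^j$ simplices which, after dilation by $m$, have finitely many shapes, and $K_{2m}$ refines $K_m$. Define $h_m:K_m\to V$ on the vertices by
\[
h_m(a)=h_0(a)+\xi+\zeta_a/m,
\]
where $\xi$ and the $\zeta_a$ are independent and uniformly distributed in a fixed small ball about the origin. Then $h_m$ is almost surely generic. The maps $\pi_M\circ h_m$ are small Lipschitz perturbations of $\pi_M\circ h_0$, so they are uniformly bi-Lipschitz triangulations. We use them to identify $K_m$ with $M$.

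For a $p$-cochain $c$ on $K_m$ put
\[
\|c\|=m^{-k}\sum_\Delta|c(\Delta)|,\qquad c^*=\sum_\Delta c(\Delta)\Delta^*,
\]
where $\Delta^*$ is the $k$-cell dual to $\Delta$, co-oriented by $\Delta$. Then $\MM(c^*)\leq C\|c\|$. If $\delta c=0$, then $c^*\cdot\partial\tau=0$ for a.e. $\tau$. We write $T|K_m$ for the cochain $\Delta\mapsto T\cdot\Delta$, and $\Pi T=(T|K_m)^*$. Averaging in $\xi$ gives, for Borel functions $F\geq0$,
\begin{equation}\label{grid}
\EE\int_{K_m^j}F\,d\HH^j\leq Cm^{n-j}\int_MF\,d\HH^n,\qquad\EE\,\big\|T|K_m\big\|\leq C\MM(T).
\end{equation}

\begin{lemma}\label{lem2.2}
Let $T$ be a connection for $u$. If $u\#T\simeq\alpha$ on $K_1^p$ with positive probability, then $T$ is an $\alpha$-connection.
\end{lemma}

\begin{proof}
Let $f:L\to V$ be simplexwise affine, with $\dim L\leq p$. Since $h_1$ is a homotopy equivalence, $f\simeq h_1\circ\phi$ for a piecewise linear map $\phi:|L|\to|K^p|$. By relative simplicial approximation, $f$ and $h_1$ extend to a simplexwise affine map $Y\to V$. Here $Y$ is a triangulated mapping cylinder of $\phi$ which contains $L$ and $K^p$ as disjoint subcomplexes.

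The same $Y$ serves for all nearby pairs $(f,h_1)$. By Fubini's theorem, the extension can be chosen generic for a.e. pair. Then $u\#T$ extends over $Y$ by \eqref{conn}, so its restriction to $L$ is homotopic to its restriction to $K^p$ composed with $\phi$. For a.e. $f$ we may take $h_1$ in the given set of positive probability, and the lemma follows.
\end{proof}

The next lemma is a form of the deformation theorem of Federer and Fleming.

\begin{lemma}\label{lem2.3}
Let $D$ be a disc. For large $m$, almost surely $D=\Pi D+A+Z$, where $A$ and $Z$ are integer chains in the chart of $D$, $Z$ is a Lipschitz cycle, and $\EE\,\MM(A)\leq C(D)/m$.
\end{lemma}

\begin{proof}
Each top simplex of the barycentric subdivision is the join of a face in $K_m^{p-1}$ and a face in the dual $k$-skeleton. Moving along the join lines defines a deformation retraction $\psi_t$ of $M\setminus K_m^{p-1}$ onto the dual $k$-skeleton, with
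\[
|\partial_t\psi_t|\leq\frac Cm,\qquad|d\psi_t(x)|\leq\frac{C}{m\operatorname{dist}(x,K_m^{p-1})}.
\]
For fixed $x$, the probability that $m\operatorname{dist}(x,K_m^{p-1})<s$ is at most $Cs^{k+1}$. Hence $\EE\sup_t|d\psi_t(x)|^k\leq C$. Almost surely $D$ misses $K_m^{p-1}$, and we set
\[
Z=-\partial\psi_\#([0,1]\times D),\qquad A=(\psi_{1\#}D-\Pi D)-\psi_\#([0,1]\times\partial D).
\]
The last term has expected mass at most $C(D)/m$. If $\Delta^*$ misses $\psi_1(\partial D)$, then $\psi_{1\#}D$ has constant multiplicity on $\Delta^*$. This multiplicity is $D\cdot\Delta$, since the preimage of the barycenter of $\Delta$ under $\psi_1$ is the interior of $\Delta$. So $\psi_{1\#}D-\Pi D$ is supported within distance $C/m$ of $\partial D$. By the bound on $d\psi_1$ and \eqref{grid}, its expected mass is at most $C\HH^k(\{x\in D:\operatorname{dist}(x,\partial D)\leq C/m\})\leq C(D)/m$.
\end{proof}

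\begin{lemma}\label{lem2.4}
Let $u\in W^{1,p}(M,N)$ and $\eps>0$. For large $m$ the following holds with probability at least $3/4$. For every $p$-cochain $c$ on $K_m$ with coefficients in $G_u$, there is a map $w\in W^{1,p}(M,N)$, continuous outside the dual $(k-1)$-skeleton, such that $w\simeq u\#c$ on $K_m^p$ and
\[
|w-u|_{L^p}\leq\eps,\qquad|dw-du|_{L^p}^p\leq C\|c\|+\eps .
\]
The constant $C$ does not depend on $u$, $\eps$, $m$ or $c$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the retraction onto $K_m^p$ given by successive radial projections from the barycenters of the simplices of dimension $n,n-1,\dots,p+1$. It is defined outside the dual $(k-1)$-skeleton. Polar coordinates give, for $F\geq0$ and $0\leq q<p+1$,
\begin{equation}\label{hom}
\int_M(F\circ\Psi)|d\Psi|^q\,d\HH^n\leq C(q)m^{-k}\int_{K_m^p}F\,d\HH^p .
\end{equation}
The trace and Poincar\'e inequalities on each simplex give
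\[
|u\circ\Psi-u|_{L^p}^p\leq Cm^{-p}\sum_{j>p}m^{j-n}\int_{K_m^j}|du|^p\,d\HH^j .
\]
Fix $\eps'>0$, and choose $t$ such that $F_t=|du|\mathbf 1_{\{|du|>t\}}$ satisfies $\int_MF_t^p\leq\eps'$. By \eqref{grid}, with probability at least $3/4$,
\[
|u\circ\Psi-u|_{L^p}^p\leq Cm^{-p}E(u),\qquad m^{-k}\int_{K_m^p}F_t^p\,d\HH^p\leq C\eps' .
\]

Fix such a triangulation and a cochain $c$. On each $p$-simplex $\Delta$, approximate $u$ by a continuous map with the same boundary values, make it constant on a tiny ball, and insert there a bubble for $c(\Delta)$. This gives a continuous map $f\simeq u\#c$ on $K_m^p$, as close to $u$ in $L^p$ as we wish, with
\[
m^{-k}\int_{K_m^p}|d(f-u)|^p\,d\HH^p\leq C\|c\|+\eps' .
\]
Put $v=f\circ\Psi$. We may assume $|v-u|_{L^p}\leq C(u)/m$. Use $|df|\leq t+F_t+|d(f-u)|$, and apply \eqref{hom} with $q=p$ and $q=p+\frac12$. For every Borel set $A\subset M$ we get
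\begin{equation}\label{equi}
\int_A|dv|^p\,d\HH^n\leq Ct^p\HH^n(A)^{1/(2p+1)}+C\|c\|+C\eps' .
\end{equation}

Let $\pi_N$ be a smooth compactly supported map of $\R^{\overline l}$ which is the nearest point projection on the closed $\delta$-neighborhood of $N$. Let $\chi$ be the nearest point retraction of $\R^{\overline l}$ onto $\overline B_\delta$. Take $\varphi_m\in C^\infty(M,\R^{\overline l})$ with $\varphi_m\to u$ in $W^{1,p}$, and define
\[
w=\pi_N\big(v+\chi(\varphi_m-v)\big).
\]
Outside the dual skeleton, $w$ is continuous and homotopic to $v$. The measure of $A=\{|\varphi_m-v|\geq\delta\}$ tends to zero as $m\to\infty$, uniformly in $c$. Outside $A$ we have $w=\pi_N\circ\varphi_m$, and $\pi_N\circ\varphi_m\to u$ in $W^{1,p}$. On $A$ we have $|dw|\leq C(|dv|+|d\varphi_m|)$. The lemma follows from \eqref{equi} by taking $\eps'$ small and then $m$ large.
\end{proof}

\section{Finding the chain formed by the bubbles\label{sec3}}

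We begin with a uniqueness statement. For functions with values in a discrete group, convergence in measure means that the set where they differ from the limit has measure tending to zero.

\begin{lemma}\label{lem3.1}
Let $e$ be a measurable alternating function of the $p$-simplices in an open cube $Q\subset\R^l$, with values in a countable abelian group. Assume that $e$ is a.e. additive under edgewise subdivision. Assume also that, for a.e. $p$-simplex $\sigma$ and $(p+1)$-simplex $\tau$ of diameter at most $r$,
\begin{equation}\label{tame}
|\{\xi:e(\sigma+\xi)\neq0\}|\leq\Lambda r^p,\qquad|\{\xi:e(\partial(\tau+\xi))\neq0\}|\leq\omega(r)r^p,
\end{equation}
where $\omega(r)\to0$ as $r\to0$. Call $y\in Q$ negligible if the functions $\sigma\mapsto e(y+r\sigma)$ tend to zero locally in measure as $r\to0$. If a.e. $p$-simplex consists of negligible points, then $e=0$ a.e.
\end{lemma}

\begin{proof}
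Let $(\sigma,\sigma')$ be a generic pair of simplices of diameter at most $r$, whose corresponding vertices are within distance $r/m$. Take the $m$-th edgewise subdivision of both, and join corresponding pieces by the standard simplicial prisms. This writes $e(\sigma')-e(\sigma)$ as a sum of at most $Cm^p$ terms $\pm e(\partial\tau)$ and at most $Cm^{p-1}$ lateral terms $\pm e(\sigma'')$. Each $\tau$ and $\sigma''$ has diameter at most $Cr/m$. Each is generic, since its list of vertices is a surjective linear function of $(\sigma,\sigma')$. By \eqref{tame},
\begin{equation}\label{prism}
|\{\xi:e(\sigma+\xi)\neq e(\sigma'+\xi)\}|\leq Cr^p\Big(\omega\Big(\frac{Cr}m\Big)+\frac\Lambda m\Big).
\end{equation}

Now fix a generic $\sigma$ and an integer $m$. Let $A$ be the set of $\xi$ with $e(\sigma+\xi)\neq0$. Let $\mathcal D_j$ be the $2^j$-th subdivision of $\sigma$; it has $2^{jp}$ pieces of diameter at most $r_j=C2^{-j}$. For a.e. $\xi\in A$, additivity gives nested simplices $\Delta_j\in\mathcal D_j$ with $e(\Delta_j+\xi)\neq0$, and the simplices $\Delta_j+\xi$ shrink to a negligible point.

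Let $\zeta$ be uniformly distributed in $(B_1^l)^{p+1}$. By the definition of a negligible point, the probability that $e(\Delta_j+\xi+r_j\zeta/m)\neq0$ tends to zero. Therefore
\[
\liminf_{j\to\infty}\sum_{\Delta\in\mathcal D_j}\mathbb P\big(e(\Delta+\xi)\neq e(\Delta+\xi+r_j\zeta/m)\big)\geq1\quad\text{for a.e. }\xi\in A .
\]
Integrate in $\xi$. Fatou's lemma and \eqref{prism} give $|A|\leq C\Lambda/m$, and $m$ is arbitrary.
\end{proof}

Let $u\in W^{1,p}(M,N)$, let $U\subset M$ be open, and suppose that $u_i\in C^\infty(U,N)$ satisfy
\begin{equation}\label{seq}
u_i\rightharpoonup u\text{ in }W^{1,p}(U),\qquad|du_i|^p\HH^n\rightharpoonup\mu=|du|^p\HH^n+\nu\text{ in }U .
\end{equation}
Then $\nu\geq0$. Let $\sigma$ be a generic $p$-simplex over $U$. If $\eta_i(\sigma)=\sup_{\partial\sigma}|u_i-u|$ is less than $\delta$, let $\beta_i(\sigma)\in G_u$ be the difference class from $u$ to $u_i$ on $\sigma$, relative to the homotopy $\pi_N((1-t)u+tu_i)$ on $\partial\sigma$. Otherwise put $\beta_i(\sigma)=0$.

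\begin{proposition}\label{prop}
After passing to a subsequence, there is a $\Gamma$-chain $T$ in $U$ with $\|T\|\leq\nu$ such that, for a.e. $p$-simplex $\sigma$ over $U$, we have $\eta_i(\sigma)\to0$ and $T\cdot\sigma$ is the class of the sequence $(\beta_i(\sigma))$. Moreover, \eqref{conn} holds for a.e. $\tau$ over $U$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The difference classes.}
The facets of $\sigma$ have dimension less than $p$. By interpolation between $L^p$ and $W^{1,p}$ on these facets, and by Fubini's theorem, $\eta_i\to0$ locally in measure. By \eqref{avg}, the same is true of
\[
\eta_i'(\sigma)=\eta_i(\sigma)\big(1+E(u_i,\partial\sigma)+E(u,\partial\sigma)\big).
\]
Pass to a subsequence along which $\eta_i'\to0$ a.e. Then, for a.e. simplex and all large $i$, $\beta_i$ is alternating and additive under any fixed subdivision, and
\begin{equation}\label{cob}
o_u(\tau)+\beta_i(\partial\tau)=0,
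\end{equation}
because $u_i$ is continuous on $\tau$.

Let $\Delta^p$ be the standard simplex. The class $\beta_i(\sigma)$ is represented on $\partial(\Delta^p\times[0,\eta_i])$ by $u$, $u_i$ and the homotopy between them. With its length metric this sphere is uniformly bi-Lipschitz to $S^p$. Hence
\begin{equation}\label{rough}
|\beta_i(\sigma)|\leq C\big(E(u_i,\sigma)+E(u,\sigma)+\eta_i'(\sigma)\big).
\end{equation}
In particular, there is $\Lambda$ such that for a.e. $\sigma$ of diameter at most $r$,
\begin{equation}\label{rare}
\limsup_{i\to\infty}|\{\xi:\beta_i(\sigma+\xi)\neq0\}|\leq\Lambda r^p .
\end{equation}

\medskip
\noindent\textbf{Step 2: Compactness.}
Fix a cube $Q\Subset V$ over $U$, and trivialize $G_u$ on it. By \eqref{cob}, \eqref{rare} and Lemma \ref{lem2.1}, the proof of \eqref{prism} applies to $\beta_i$, with $\limsup_i$ on the left. Take $r=\operatorname{diam}Q$, and integrate over the pairs $(\sigma,\sigma')$ modulo translation. Cut $Q^{p+1}$ into $m^{l(p+1)}$ equal cubes, and replace $\beta_i$ on each by a most frequent value. The resulting step function differs from $\beta_i$ on a set whose measure has upper limit at most $C(\omega(C/m)+\Lambda/m)$ as $i\to\infty$.

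So for each $j$ there are a finite partition of $Q^{p+1}$ and functions $s_{j,i}$, constant on its parts, with
\[
\limsup_{i\to\infty}|\{\beta_i\neq s_{j,i}\}|<2^{-j}.
\]
For fixed $j$ there are only finitely many possibilities for the set $\{s_{j,i}\neq s_{j+1,i}\}$. By a diagonal argument we may assume that it equals a fixed set $Z_j$ for large $i$. Then $|Z_j|<2^{1-j}$. Let $s_j$ be the class of $(s_{j,i})_i$ modulo eventually zero sequences. Since $s_j=s_{j+1}$ outside $Z_j$, the $s_j$ are a.e. eventually equal to a measurable function $\beta$ with countably many values.

Choose a representative sequence for each value, and let $\beta^i(\sigma)$ be the $i$-th term of the one chosen for $\beta(\sigma)$. Outside $\bigcup_{j'\geq j}Z_{j'}$ we have $\beta^i=s_{j,i}$ for large $i$. Thus $|\{\beta_i\neq\beta^i\}|\to0$. Pass to a subsequence along which these measures are summable and the norms of each representative converge in $[0,\infty]$. Then for a.e. $\sigma$, $\beta(\sigma)$ is the class of $(\beta_i(\sigma))$ and $|\beta(\sigma)|=\lim|\beta_i(\sigma)|$. This limit is finite a.e. by \eqref{rough} and Fatou's lemma, so $\beta(\sigma)\in\Gamma$.

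We do this for countably many cubes covering the part of $V$ over $U$. By subdivision, $(\beta_i(\sigma))$ defines an element $\beta(\sigma)$ for a.e. $\sigma$ over $U$. The function $\beta$ is additive, and $\beta(\partial\tau)=-o_u(\tau)$. In each cube, $\beta$ satisfies the first inequality in \eqref{tame}. In the situation of \eqref{loc}, with $A\subset U$ compact, Fatou's lemma also gives in each cube
\begin{equation}\label{locbeta}
\rho^{-l}\int_{B_\rho}|\beta(\sigma+\xi)|\,d\xi\leq C\lambda^p\rho^{-n}\mu(A).
\end{equation}

\medskip
\noindent\textbf{Step 3: The multiplicity.}
The set
\[
Y=\Big\{x\in U:\limsup_{r\to0}r^{-k}\mu(B_r(x))>0\Big\}
\]
has $\sigma$-finite $\HH^k$ measure. Split it into a countably $k$-rectifiable Borel set $\Sigma$ and a purely unrectifiable set $Y'$. Cover almost all of $\Sigma$ by $C^1$ submanifolds, and differentiate $\mu$ along them (\cite{F}, 2.9 and 2.10.19). After moving an $\HH^k$-null set from $\Sigma$ to $Y'$, we have at every $x\in\Sigma$, as $r\to 0$,
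\begin{equation}\label{blow}
r^{-k}\mu(x+r\,\cdot\,)\rightharpoonup\Theta(x)\HH^k\res T_x\Sigma,\qquad r^{-k}\int_{B_r(x)}|du|^p\,d\HH^n\to0 .
\end{equation}
Here $\Theta$ is finite and $\Theta\HH^k\res\Sigma\leq\nu$.

Fix $x\in\Sigma$, a co-orientation of $T_x\Sigma$ and a lift of $u$ near $x$. For $y$ in the fiber of $V$ over $x$, put $W_y=(d\pi_M(y))^{-1}(T_x\Sigma)$. This is a co-oriented subspace of codimension $p$ in $\R^l$. We claim that there is $\theta(x)\in\Gamma$, independent of $y$, such that
\begin{equation}\label{tan}
\beta(y+r\sigma)\to(W_y\cdot\sigma)\,\theta(x)\quad\text{locally in measure as }r\to0 .
\end{equation}
On the simplices which miss $W_y$, this follows from \eqref{locbeta} and \eqref{blow}, with $\lambda$ and $\rho$ comparable to $r$. Since $\beta$ is alternating, it remains to consider the set $\Omega_y$ of simplices which cross $W_y$ positively at an interior point. This set is open and connected, as one sees by projecting to $\R^l/W_y$.

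Let $\mathcal O$ be a small ball about a point of $\Omega_y$, and let $y'$ be a point of the same fiber, equal or close to $y$. For $\sigma,\sigma'\in\mathcal O$, consider the standard prism between $y+r\sigma$ and $y'+r\sigma'$. Since $\pi_M$ is constant on the segment $[y,y']$, its compositions with the simplices of the prism are $Cr$-Lipschitz and take values in $B_{Cr}(x)$. The lateral faces are mapped at distance at least $r/C$ from $x+T_x\Sigma$. By \eqref{loc}, \eqref{locbeta} and \eqref{blow}, $o_u$ vanishes on the simplices of the prism and $\beta$ vanishes on its lateral faces, except for a set of pairs of measure $o(1)$. Hence
\begin{equation}\label{pairs}
|\{(\sigma,\sigma')\in\mathcal O^2:\beta(y+r\sigma)\neq\beta(y'+r\sigma')\}|\to0 .
\end{equation}
Take $y'=y$ first. Then $\beta$ takes a single value $g(r)$ on a proportion $1-o(1)$ of $y+r\mathcal O$. For $r'$ close to $r$, the sets $r\mathcal O$ and $r'\mathcal O$ nearly coincide. So $g(r)$ is locally constant, and hence constant, for small $r$. This constant is independent of $\mathcal O$, because $\Omega_y$ is connected. By \eqref{pairs} it is locally constant in $y$, and the fiber is connected. This proves \eqref{tan}, which also shows that $\theta$ is measurable and takes countably many values.

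\medskip
\noindent\textbf{Step 4: The bound $|\theta|\leq\Theta$.}
Take $y=x$, a sequence $r\to0$, and a generic $\sigma\in\Omega_x$. Let $J$ be the Jacobian of the orthogonal projection from $\sigma$ to $W_x^\perp$. We may choose $\sigma$ with $J$ as close to $1$ as we wish. For small $\xi$ put
\[
\sigma'=x+r(\sigma+\xi),\qquad a_i=E(u,\sigma')+E(u,\partial\sigma')+E(u_i,\partial\sigma').
\]
Suppose that $a_i$ is small and $i$ is large. Then $u$ and $u_i$ send $\partial\sigma'$ into one small ball of $N$, with oscillation at most $Ca_i^{1/p}$. Extend both maps to the $p$-plane of $\sigma'$, using values in this ball and additional energy at most $Ca_i$, so that they are constant near infinity. The extension of $u$ has energy less than $\eps_0$, and so it is null homotopic. The extension of $u_i$ therefore represents $\beta_i(\sigma')$. By conformal invariance,
\begin{equation}\label{sharp}
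\min\{|\beta_i(\sigma')|,|\theta(x)|\}\leq\int_{\sigma'}|d(u_i\circ\pi_M)|^p\,d\HH^p+Ca_i .
\end{equation}
We let $C$ depend on $\sigma$ and $\theta(x)$, so that \eqref{sharp} also holds when $a_i$ is not small.

Average \eqref{sharp} against a smooth probability density $\varrho(\xi)$ with small support. Let $i\to\infty$ and then $r\to0$. The left side tends to $|\theta(x)|$ by \eqref{tan}. The mean of $a_i$ tends to zero by \eqref{loc} and \eqref{blow}, since $\partial\sigma$ misses $W_x$. The operator norm of $d\pi_M$ on $\sigma'$ is $1+O(r)$. So by \eqref{blow} the mean of the integral has upper limit at most
\[
\Theta(x)\int_{W_x}\int_\sigma\varrho(z-s)\,d\HH^p(s)\,d\HH^{l-p}(z)=\frac{\Theta(x)}J .
\]
Thus $|\theta(x)|\leq\Theta(x)$, and $T=(\Sigma,\theta)$ is a $\Gamma$-chain with $\|T\|\leq\nu$.

\medskip
\noindent\textbf{Step 5: Identification.}
In each cube we apply Lemma \ref{lem3.1} to $e(\sigma)=\beta(\sigma)-T\cdot\sigma$. The estimates \eqref{tame} follow from Step 2, \eqref{avg} and Lemma \ref{lem2.1}. Points over $U\setminus Y$ are negligible by \eqref{loc} and \eqref{locbeta}, since $\|T\|\leq\mu$.

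For $\HH^k$-a.e. $x\in\Sigma$ there is a disc $D$, centered at $x$ and tangent to $T_x\Sigma$, such that $\|T-\theta(x)D\|(B_r(x))=o(r^k)$. By \eqref{loc}, $T\cdot(y+r\sigma)$ then has the same limit as in \eqref{tan}, so all points over $x$ are negligible. We add the exceptional null set to $Y'$.

It remains to see that a.e. $p$-simplex misses $\pi_M^{-1}(Y')$. Locally this set is diffeomorphic to $Y'\times B^{l-n}$, so it has $\sigma$-finite $\HH^{l-p}$ measure. It is also purely unrectifiable. Indeed, suppose that it contains an $(l-p)$-rectifiable set of positive measure. If the projection of this set to $B^{l-n}$ has full rank on a part of positive measure, the coarea formula gives a $k$-rectifiable subset of $Y'$ of positive measure. Otherwise the projection to $M$ has rank at least $k+1$ a.e., and $\HH^{k+1}(Y')>0$. Both are impossible. By the Besicovitch--Federer structure theorem (\cite{F}, 3.3.13), a.e. affine $p$-plane misses $\pi_M^{-1}(Y')$.

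Hence $e=0$ a.e. in each cube, and by subdivision $\beta(\sigma)=T\cdot\sigma$ for a.e. $\sigma$ over $U$. Now \eqref{conn} follows from \eqref{cob}.
\end{proof}

We now return from $\Gamma$ to $G$, at an arbitrarily small cost in mass.

\begin{lemma}\label{lem3.2}
Take $U=M$ in Proposition \ref{prop}, and let $\eps>0$ be small. For all large $i$ in the subsequence, $u$ has a $[u_i]$-connection $S$ with $\MM(S)\leq\MM(T)+C\eps$.
\end{lemma}

\begin{proof}
Suppose that $S_0$ is a chain, $T'$ is a $\Gamma$-chain, and $S_0+T'$ satisfies \eqref{conn}. Write $T'=P+R$ as in \eqref{discs}. Choose representatives $(g_{a,i})_i$ of the $g_a$, and put $P_i=\sum_ag_{a,i}D_a$. Then $\MM(P_i)\leq\MM(T')+2\eps$ for large $i$. We claim that for all large $i$ there is a $\Gamma$-chain $R'$ with $\MM(R')\leq C\eps$ such that $S_0+P_i+R'$ satisfies \eqref{conn}.

Let $A_a$ be the chain given by Lemma \ref{lem2.3} for $D_a$. Fix a large $m$ and a generic triangulation for which $\gamma=R|K_m$ satisfies $\|\gamma\|\leq C\eps$, and $\sum_a(|g_a|+1)\MM(A_a)\leq\eps$. Choose representatives $(\gamma_i)$ of $\gamma$, and put
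\[
c=T'|K_m,\qquad c_i=P_i|K_m+\gamma_i .
\]
The cochain $\delta c=-o_u-\delta(S_0|K_m)$ has values in $G$, and $K_m$ is finite. Hence $\delta c_i=\delta c$ for large $i$, and adding $(c_i-c)^*$ preserves \eqref{conn}. Up to a trivial chain, $T'+(c_i-c)^*$ equals $P_i+R'$, where
\[
R'=R+(\gamma_i-\gamma)^*-\sum_a(g_{a,i}-g_a)A_a .
\]
This has mass at most $C\eps$ for large $i$, which proves the claim.

Apply the claim with $S_0=0$ and $T'=T$; from now on $P_i$ and $R$ refer to this first application. Fix a large $i$. Apply the claim again to the pair $(P_i,R')$ with $\eps/2$, and continue with $\eps/4,\eps/8,\dots$. The successive sums of discs have coefficients in $G$. Their masses after the first step are at most $C2^{-j}\eps$, and the remainders tend to zero in mass. Since nonzero multiplicities have norm at least $\eps_0$, the series of these sums converges in mass to a chain $S$. It is a connection, and $\MM(S-P_i)\leq C\eps$.

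Finally consider the random triangulation $K_1$. By \eqref{grid}, the cochains $R|K_1$ and $(S-P_i)|K_1$ both vanish with probability at least $1-C\eps$. Almost surely, if $R|K_1=0$, then Proposition \ref{prop} gives $P_i|K_1=\beta_i$ and $u\#\beta_i\simeq u_i$ on $K_1^p$ for all large $i$. So if $i$ was chosen large enough, $u\#S\simeq u_i$ on $K_1^p$ with positive probability. We conclude by Lemma \ref{lem2.2}.
\end{proof}

\section{Identifying the weak limits and their relaxed energy\label{sec4}}

We prove Theorem \ref{thm1.2} first, and then Theorem \ref{thm1.1} and the corollaries.

\begin{proof}[Proof of Theorem \ref{thm1.2}]
Let $u_i\rightharpoonup u$ be smooth. Pass to a subsequence which realizes $\liminf E(u_i)$ and satisfies \eqref{seq} with $U=M$. Proposition \ref{prop} and Lemma \ref{lem3.2} give, for some $i$, a $[u_i]$-connection $S$ with
\[
E(u)+\MM(S)\leq E(u)+\nu(M)+C\eps=\lim_{j\to\infty}E(u_j)+C\eps .
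\]
This proves the lower bounds for $\overline E_\alpha$ and $\overline E$. The upper bounds follow from the last assertion of the theorem, which we now prove. Let $T$ be an $\alpha$-connection for $u$, and let $\eps>0$.

\medskip
\noindent\textbf{Step 1: Reduction to a polyhedral singular set.}
Write $T=P+R$ as in \eqref{discs}. By Lemma \ref{lem2.3}, $\Pi T$ differs by a trivial chain from
\[
T'=P-\sum_ag_aA_a+\Pi R .
\]
By \eqref{grid} and Lemmas \ref{lem2.3} and \ref{lem2.4}, we can fix a large $m$ and a generic triangulation for which $\MM(T'-T)\leq C\eps$ and the conclusion of Lemma \ref{lem2.4} holds. Let $M_0$ be the complement of the dual $(k-1)$-skeleton. Taking $c=0$, we obtain a map $w$, continuous on $M_0$, with $|w-u|_{W^{1,p}}^p\leq C\eps$ and $w\simeq u$ on $K_m^p$. This homotopy identifies $G_w$ isometrically with $G_u$ over $K_m^p$, and hence over $M$.

We claim that $\Pi T$ is an $\alpha$-connection for $w$. A generic $p$-complex lies over $M_0$. It is homotopic within $M_0$ to a simplicial map $\phi$ from a subdivision into $K_m^p$. Put this homotopy in general position with respect to the dual $k$-cells. Along it, $w$ is continuous and intersection with $\Pi T$ is a cocycle, because the boundaries of the dual $k$-cells lie outside $M_0$. So $w\#\Pi T$ extends over the homotopy. At the other end this map is
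\[
\big(w\#(T|K_m)\big)\circ\phi\simeq(u\#T)\circ\phi\simeq\alpha\circ\phi .
\]
This proves the claim. It follows that $T'$ is also an $\alpha$-connection for $w$.

\medskip
\noindent\textbf{Step 2: Insertion of dipoles.}
Write $T'=P'+R'$ as in \eqref{discs}, with the discs contained in $M_0$. We work in disjoint small neighborhoods of these discs, convex in their charts. Let $gD$ be a term of $P'$, with coordinates $x=(s,z)\in\R^k\times\R^p$ and $D=\{|s|\leq\rho,\ z=0\}$.

First smooth $w$ near $D$. Since $D$ has zero $p$-capacity, there is a Lipschitz function $0\leq\zeta\leq1$ which vanishes near $D$, equals $1$ outside an arbitrarily small neighborhood of $D$, and has $|d\zeta|_{L^p}$ arbitrarily small. Replace $w(x)$ by $w(\zeta(x)x)$. These changes are homotopies on $M_0$, and they are arbitrarily small in $W^{1,p}$. So we may assume that $w$ is constant near $D$.

Let $b$ be a bubble for $g$, based at the lifted value of this constant, with energy at most $(1+\eps)|g|$. Project it to $N$. For small $\eta>0$ define
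\[
w'(s,z)=b\Big(\frac z{\eta(\rho-|s|)}\Big)\quad\text{if }|z|<\eta(\rho-|s|).
\]
Do this for every disc, let $X$ be the union of the regions used, and put $w'=w$ outside $X$. On each region, $|d_sw'|\leq\eta|d_zw'|$, and $\int|d_zw'|^p\,dz$ is the energy of $b$ for every $|s|<\rho$. So $w'\in W^{1,p}(M,N)$. Since $\MM(P'-T)\leq C\eps$, we can choose $\eta=\eta(\eps)$ so that
\begin{equation}\label{dip}
\HH^n(X)\to0,\qquad|dw'|^p\HH^n\res X\rightharpoonup\|T\|\quad\text{as }\eps\to0 .
\end{equation}

Identify $G_{w'}$ with $G_w$ through lifts which agree outside $X$. A generic $p$-complex misses the boundaries of the discs. It crosses the discs transversally, at finitely many interior points of its $p$-simplices. On such a complex, decreasing $\eta$ is a homotopy of $w'$. For very small $\eta$, the map $w'$ is $w$ with a bubble $\pm g$ inserted at each crossing. Thus $w'\#R'\simeq w\#(P'+R')$, and $R'$ is an $\alpha$-connection for $w'$.

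\medskip
\noindent\textbf{Step 3: Removal of the remainder.}
Apply Lemma \ref{lem2.4} to $w'$, with a new random triangulation and $c=R'|K_m$. By \eqref{grid} we may assume $\|c\|\leq C\eps$. The resulting map satisfies the hypotheses of Theorem \ref{thmHL}. So there is a smooth map $v_\eps$ in the class $\alpha$ with $|v_\eps-w'|_{W^{1,p}}^p\leq C\eps$. As $\eps\to0$,
\[
v_\eps\to u\quad\text{and}\quad dv_\eps-du-\mathbf 1_X\,dw'\to0\quad\text{in }L^p .
\]
By \eqref{dip}, $v_\eps\rightharpoonup u$, $dv_\eps\to du$ in measure, and $|dv_\eps|^p\HH^n\rightharpoonup|du|^p\HH^n+\|T\|$. A suitable sequence $\eps\to0$ gives the maps $u_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
A map in $H_W^{1,p}(M,N)$ belongs to $\mathcal E$ by section 7 of \cite{HL2}. It has a connection by Theorem \ref{thm1.2}, and it is clearly a weak limit locally.

Conversely, let $\alpha$ extend $u_{\#,p}(h)$; this condition does not depend on the triangulation. Assume that $u$ has a connection, or that it is locally a weak limit of smooth maps. In both cases there are a finite open cover $(U_a)$ of $M$ and $\Gamma$-chains $T_a$ satisfying \eqref{conn} over $U_a$. In the second case this follows from Proposition \ref{prop}. We will show that $\overline E_\alpha(u)<\infty$. Theorem \ref{thm1.2} then provides an $\alpha$-connection and the required sequence. Below, constants may depend on all these data, but not on $m$.

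\medskip
\noindent\textbf{Step 1: A mapping cylinder.}
Let $(\chi_a)$ be a smooth partition of unity subordinate to $(U_a)$. We take the triangulation $K$ of Section \ref{sec2} fine and the perturbations small. Then each simplex used below lies over $U_a$ as soon as one of its vertices lies over the support of $\chi_a$.

For a vertex $x$ of $K_m$, let $\phi(x)$ be a vertex of $K$ at which the barycentric coordinate of $x$ is largest. This defines a simplicial map $\phi:K_m\to K$ homotopic to the identity. If $\dim\phi(\Delta)\geq j$, then $j+1$ positive barycentric coordinates agree on $\Delta$ up to $C/m$. Hence
\begin{equation}\label{count}
\#\{\Delta\in K_m:\dim\phi(\Delta)\geq j\}\leq Cm^{n-j}.
\end{equation}
Let $Y$ be the simplicial mapping cylinder of $\phi$. Its vertices are those of disjoint copies of $K_m$ and $K$, ordered with those of $K_m$ first. The prism over $\Delta=[x_0,\dots,x_p]\in K_m$ is
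\[
H\Delta=\sum_{j=0}^p(-1)^j[x_0,\dots,x_j,\phi(x_j),\dots,\phi(x_p)],
\]
where terms with a repeated vertex are omitted. Map $Y$ affinely to $V$ using $h_m$ and $h_1$, with the same translation $\xi$ and independent perturbations of the vertices. This map is almost surely generic.

\medskip
\noindent\textbf{Step 2: Patching the local chains.}
Let $s$ be a further independent variable, uniform in $[0,1]$. For a vertex $x$ of $Y$, regarded as a point of $V$, let $a(x)$ be the least $a$ with $\chi_1(x)+\dots+\chi_a(x)>s$. For fixed $x$ and $x'$, the probability that $a(x)\neq a(x')$ is at most $C|x-x'|$. Define cochains on the ordered simplices of $Y$ by
\[
t[x_0,\dots,x_p]=T_{a(x_0)}\cdot[x_0,\dots,x_p],\qquad z=o_u+\delta t .
\]
By \eqref{conn} for $T_{a(x_0)}$,
\[
z[x_0,\dots,x_{p+1}]=\big(T_{a(x_1)}-T_{a(x_0)}\big)\cdot[x_1,\dots,x_{p+1}].
\]
Average in $s$ and then in $\xi$. By \eqref{avg}, the mean norm of this element is at most $C|x_0-x_1|\,\HH^p([x_1,\dots,x_{p+1}])$. For the $j$-th term of $H\Delta$, this is at most $Cm^{-j}$. By \eqref{count}, that term is present for at most $Cm^{k+j}$ simplices $\Delta$. Together with \eqref{grid}, this gives
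\begin{equation}\label{patch}
\EE\big(\|z\circ H\|+\big\|t|K_m\big\|+\big\|t|K\big\|\big)\leq C .
\end{equation}

\medskip
\noindent\textbf{Step 3: Conclusion.}
Since $u\simeq\alpha$ on $K^{p-1}$, there is a cochain $c_1$ on $K$, with coefficients in $G_u$, such that $u\#c_1\simeq\alpha$ on $K^p$. It depends only on $h_1$, whose law does not depend on $m$. So with probability greater than $1/2$, $\|c_1\|$ and the three norms in \eqref{patch} are bounded by a constant independent of $m$. For large $m$, fix an outcome for which these bounds and the conclusion of Lemma \ref{lem2.4} hold.

The complex $Y$ is finite. Replace $t$ by a sufficiently late term of a representing sequence, and redefine $z=o_u+\delta t$ accordingly. Now $t$ and $z$ have coefficients in $G_u$, and the bounds are at most doubled.

The obstruction cocycle of $u\#t$ on $Y$ is $z$. So the difference cochain between its restriction to $K_m^p$ and its restriction to $K^p$ composed with $\phi$ is $\pm z\circ H$. With this sign, the cochain
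\[
c=t|K_m\pm z\circ H+\phi^*(c_1-t|K)
\]
satisfies $u\#c\simeq(u\#c_1)\circ\phi\simeq\alpha$ on $K_m^p$. By \eqref{count} with $j=p$, we have $\|c\|\leq C$. Lemma \ref{lem2.4} and Theorem \ref{thmHL} now give smooth maps in the class $\alpha$, with uniformly bounded energy, arbitrarily close to $u$ in $L^p$. Hence $\overline E_\alpha(u)<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.1}]
The class $u_{\#,p}(h)$ always extends to the $p$-skeleton. So the extension property gives $\mathcal E=W^{1,p}(M,N)$, and the two conditions are sufficient by Theorem \ref{thm1.1}.

The extension property is necessary by theorem 7.1 of \cite{HL2}. Let $u\in W^{1,p}(B^n,N)$, and choose a Lebesgue point $a\in B_{1/2}$ with $\int|du(y)|^p|y-a|^{1-n}dy<\infty$. Extend $u$ by $u\big(a+(2-|x|)(x/|x|-a)\big)$ for $1<|x|<2$, and by $u(a)$ for $|x|\geq2$. Placing $B_3$ in a chart, we obtain a map in $W^{1,p}(M,N)$. Its smooth weak approximations restrict to smooth weak approximations of $u$.
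\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.2}]
The multiplicity in Proposition \ref{prop} takes countably many values, and each is a bounded sequence in $G$. Along a diagonal subsequence they are all eventually constant. Then $T$ is a chain with $\|T\|\leq\nu$, and $T\cdot\sigma=\beta_i(\sigma)$ for a.e. $\sigma$ and all large $i$. So $T$ is an $\alpha$-connection. By Theorem \ref{thm1.2},
\[
\overline E_\alpha(u)\leq E(u)+\MM(T)\leq E(u)+\nu(M)=\lim_{i\to\infty}E(u_i).
\]
If $(u_i)$ is minimizing in $\alpha$, then equality holds throughout, and $\nu=\|T\|$. If $\overline E_\alpha(u)<\infty$, choose instead a sequence $u_i\rightharpoonup u$ in $\alpha$ with $E(u_i)\to\overline E_\alpha(u)$. Equality holds again, so $T$ has least mass.
\end{proof}

\end{document}
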